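\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\HF}{\mathbf{H}\mathfrak{F}}
\newcommand{\LHF}{\mathbf{LH}\mathfrak{F}}
\newcommand{\FP}{\mathrm{FP}_\infty}
\newcommand{\iso}{\cong}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rm}[Thm]{Remark}

\title[Finite generation of cohomology]{Finite generation of the cohomology of infinite groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every group of type $\FP$ in Kropholler's class $\LHF$ has a finitely generated cohomology ring, over any noetherian ring of coefficients. Away from the defining characteristic, the same holds for Kac-Moody groups over finite fields and for $S$-arithmetic subgroups of reductive groups over global function fields.
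\end{abstract}
\maketitle

\section{Introduction}\label{Introduction}

The cohomology ring of a finite group is finitely generated, by the theorem of Venkov and Evens (\cite{Venkov}, \cite{Evens}). Its extensions to infinite groups, which begin with the work of Quillen (\cite{Quillen}), are of two kinds. Finite generation holds for groups of type $\FP$ and finite virtual cohomological dimension (see \cite{Meir}, Proposition 3.1). It also holds, with coefficients in a prime field, for groups acting cocompactly with finite stabilizers on a suitably acyclic complex (Broto and Kitchloo, \cite{BK}). Both kinds belong to the class $\LHF$ of hierarchically decomposable groups introduced by Kropholler (\cite{Kropholler}). However, a group of type $\FP$ in this class may have no torsion-free subgroup of finite index (\cite{Raghunathan}), and it may have no cocompact classifying space for proper actions (\cite{LN}). In 1997 Benson (\cite{Benson}) extended the theory of complexity and varieties to all these groups. That theory describes cohomology up to nilpotent elements. To our knowledge, it has remained open whether the cohomology ring itself is finitely generated.

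We prove that it is (Theorem \ref{Main}): if $k$ is a commutative noetherian ring and $G$ is a group in $\LHF$ of type $\FP$ over $k$, then $H^*(G;k)$ is a finitely generated $k$-algebra. The proof rests on a nilpotence condition (section \ref{nilpotence}). This condition provides cohomology classes which behave like the Chern classes of a faithful representation, even when $G$ has no such representation (section \ref{Chern}). With these classes, finite generation of the ring reduces to finite generation of finitely many cohomology groups (section \ref{Koszul}).

The same reduction applies to two families of groups which in general are not of type $\FP$ and have finite subgroups of unbounded order. These are the Kac-Moody groups over a finite field (section \ref{KM}) and the $S$-arithmetic subgroups of reductive groups over a global function field (section \ref{arithmetic}). In both cases the unipotent radicals of parabolic subgroups become acyclic once the characteristic $p$ is inverted. For the arithmetic groups we prove that each integral homology group is the direct sum of a finitely generated group and a $p$-group of finite exponent (Theorem \ref{homology}). Earlier finiteness theorems of this type are due to Serre in rank one (\cite{Serre}, II.2), to Harder for split groups and rational coefficients (\cite{Harder77}), and to Quillen for general linear groups and one place (\cite{Grayson}).

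The last section shows, by examples, that the hypotheses of these results cannot be omitted.

\section{Hierarchically decomposable groups}\label{prelim}

This section collects definitions and conventions. We refer to \cite{Brown} for group cohomology and to \cite{Kropholler} for the hierarchy.

Let $\mathbf{H}_0\mathfrak{F}$ be the class of finite groups. For an ordinal $\alpha>0$, a group is in $\mathbf{H}_\alpha\mathfrak{F}$ if it acts on a finite dimensional contractible complex in such a way that each cell stabilizer is in $\mathbf{H}_\beta\mathfrak{F}$ for some $\beta<\alpha$. The union of these classes is $\HF$. A group is in $\LHF$ if all its finitely generated subgroups are in $\HF$. In all our complexes the stabilizer of a cell fixes it pointwise.

A module is of type $\FP$ if it has a resolution by finitely generated projective modules. A group $G$ is of type $\FP$ over $k$ if the trivial $kG$-module $k$ is of type $\FP$. For $k\ne0$ this implies that $G$ is finitely generated and that $H^*(G;-)$ commutes with direct sums of $kG$-modules.

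The following conventions remain in force until the end of the paper.

\begin{enumerate}
\item $k$ is a non-zero commutative noetherian ring. $\Lambda$ is the ring obtained from $\Z$ by inverting the primes which are invertible in $k$.
\item $N$ denotes a positive integer with no prime factor invertible in $k$. A group is \emph{$N$-bounded} if it is finite and its order is the product of a divisor of $N$ and an integer invertible in $k$. This property passes to subgroups.
\item $D(kG)$ is the derived category of $kG$-modules, and $\otimes$ is the derived tensor product over $k$, with the diagonal action. We write $\Ext^t_{kG}(C,M)=\Hom_{D(kG)}(C,M[t])$.
\item $C_*(X)$ is the chain complex of a $G$-complex $X$ with coefficients in $k$. Thus $H^*_G(X;k)=\Ext^*_{kG}(C_*(X),k)$ is the cohomology of the Borel construction.
\end{enumerate}

The even degree part of $H^*(G;k)$ acts on every $\Ext^*_{kG}(C,M)$. The long exact sequences associated to triangles are linear for this action.

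\section{A nilpotence condition}\label{nilpotence}

Let $Y$ be a non-empty $G$-set. Let $E_Y$ be the complex given by the augmentation $k[Y]\to k$, placed in homological degrees $1$ and $0$. Let $\xi_Y\colon k\to E_Y$ be the inclusion of the term of degree zero.

The $n$-fold join $Y^{*n}$ is a $G$-complex of dimension $n-1$, and each of its stabilizers fixes a point of $Y$. Its augmented chain complex, shifted by one degree, is $E_Y^{\otimes n}$. So there is a triangle
$$
C_*(Y^{*n})\longrightarrow k\xrightarrow{\ \xi_Y^{\otimes n}\ }E_Y^{\otimes n}\longrightarrow C_*(Y^{*n})[1].\eqno(\ast)
$$
We shall work with groups which satisfy the following \textbf{nilpotence condition}.

\medskip
\textbf{(NC)} There are integers $N,n\ge1$ and a non-empty $G$-set $Y$ with $N$-bounded stabilizers such that $\xi_Y^{\otimes n}=0$ in $D(kG)$.

\medskip
The set $Y$ may have infinitely many orbits. For finite groups, conditions of this form were studied systematically by Mathew, Naumann and Noel (\cite{MNN}). See \cite{GP} for descent over infinite groups. We need two sources of examples.

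\begin{Prop}\label{action}
If $G$ acts on a finite dimensional contractible complex $X$ with $N$-bounded stabilizers, then $G$ satisfies (NC).
\end{Prop}

\begin{proof}
Let $Y$ be the set of cells of $X$ and let $n=\dim X+1$. If $F$ is the stabilizer of a cell, then $(Y^{*n})^F=(Y^F)^{*n}$ is $(n-2)$-connected. Hence a $G$-map $X\to Y^{*n}$ can be constructed by induction on the skeleta. Since $C_*(X)\iso k$ in $D(kG)$, the first map in $(\ast)$ has a section. Therefore the second map is zero.
\end{proof}

The next proof is the vanishing argument of \cite{Kropholler}, applied to a functor other than complete cohomology. Compare the structure theorem for modules of type $\FP$ in \cite{Benson}.

\begin{Prop}\label{hierarchy}
If $G$ is in $\LHF$ and is of type $\FP$ over $k$, then $G$ satisfies (NC).
\end{Prop}

\begin{proof}
$G$ is finitely generated, so it is countable and lies in $\HF$. Choose a sequence $F_1,F_2,\ldots$ of finite subgroups in which every finite subgroup of $G$ occurs infinitely often. Write $E_j$ and $\xi_j$ for the complex and the map associated to $G/F_j$. For a $kG$-module $M$ and $t\in\Z$, define
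$$
h^t(M)=\colim_n\Hom_{D(kG)}\big(k,M\otimes E_1\otimes\cdots\otimes E_n[t]\big),
$$
with transition maps induced by the $\xi_j$. A short exact sequence of modules gives a long exact sequence for $h^*$.

The complex $E_j$ is quasi-isomorphic to $I_j[1]$, where the augmentation kernel $I_j$ is free over $k$. So the $n$-th term of the colimit is $H^{t+n}(G;M\otimes I_1\otimes\cdots\otimes I_n)$. It follows that $h^*$ commutes with direct sums.

We claim that $h^*(k[G/H])=0$ for every subgroup $H\le G$ in $\mathbf{H}_\alpha\mathfrak{F}$, and we argue by induction on $\alpha$. Let $H$ be finite. Whenever $F_j=H$, the map
$$1\otimes\xi_j\colon k[G/H]\longrightarrow k[G/H]\otimes E_j$$
is null homotopic, a homotopy being given by the diagonal of $G/H$. So infinitely many transition maps vanish, and the colimit is zero.

If $\alpha>0$, take the chain complex of a contractible $H$-complex as in the definition and induce it to $G$. We obtain an exact sequence
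$$0\to C_d\to\cdots\to C_0\to k[G/H]\to0$$
in which each $C_i$ is a direct sum of modules $k[G/H']$, with $H'$ in an earlier class. Then $h^*(C_i)=0$ for all $i$, and the claim follows.

Taking $H=G$ gives $h^0(k)=0$. Hence the identity of $k$ dies at a finite stage, which means that $\xi_1\otimes\cdots\otimes\xi_n=0$ for some $n$. Let $Y$ be the disjoint union of $G/F_1,\ldots,G/F_n$. Its stabilizers are $N$-bounded for some $N$. Since $\xi_Y$ factors through each $\xi_j$ with $j\le n$, we have $\xi_Y^{\otimes n}=0$.
\end{proof}

\begin{Rm}
For $k=\Z$ this proposition also follows from \ref{action}, by the bound on finite subgroups in \cite{Kropholler} and the theorem of Kropholler and Mislin (\cite{KM}). Those results assume type $\FP$ over $\Z$.
\end{Rm}

The nilpotence condition lets us pass from a finite dimensional complex back to the group.

\begin{Lem}\label{descent}
Assume $\xi_Y^{\otimes n}=0$ and regard $Y$ as the first factor of $X=Y^{*(n+1)}$. For every $u\in H^d_G(X;k)$ there is a class in $H^d(G;k)$ with the same restriction to $H^d_G(Y;k)$.
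\end{Lem}

\begin{proof}
The inclusion $Y\subset X$ gives a map from the triangle $(\ast)$ for $Y$ to the triangle $(\ast)$ for $X$. On the third terms this map is
$$1\otimes\xi_Y^{\otimes n}\colon E_Y\longrightarrow E_Y^{\otimes(n+1)},$$
which is zero. Therefore the composite $E_Y[-1]\to C_*(Y)\to C_*(X)$ is zero. It follows that the restriction of $u\colon C_*(X)\to k[d]$ to $C_*(Y)$ factors through the augmentation $C_*(Y)\to k$.
\end{proof}

\section{The Chern classes of the regular representation}\label{Chern}

Here we construct cohomology classes of $G$ with prescribed restrictions to the stabilizers of $Y$. The method of raising a compatible family of classes to a power is Quillen's (\cite{Quillen}). For a related argument in the cocompact case see \cite{BK}.

Let $\mathcal{Q}$ be the class of groups whose order is a prime power dividing $N$, the trivial group included. It has finitely many isomorphism types. For $Q\in\mathcal{Q}$ let $\rho_Q$ be the sum of $N/|Q|$ copies of the complex regular representation. This is a faithful representation of dimension $N$, and its restriction to a subgroup $Q'$ is isomorphic to $\rho_{Q'}$.

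\begin{Lem}\label{classes}
Let $F$ be an $N$-bounded group and let $1\le i\le N$. There is a unique class $c_i(F)\in H^{2i}(F;\Lambda)$ which restricts to the Chern class $c_i(\rho_Q)$ on every subgroup $Q\le F$ in $\mathcal{Q}$. It satisfies $Nc_i(F)=0$, and $f^*c_i(F)=c_i(F')$ for every monomorphism $f\colon F'\to F$.
\end{Lem}

\begin{proof}
$H^{2i}(F;\Lambda)$ is the direct sum, over the primes $\ell$ dividing $N$, of the $\ell$-primary components of $H^{2i}(F;\Z)$. In particular it is killed by $N$. If $Q$ is a Sylow $\ell$-subgroup, restriction identifies the $\ell$-primary component with the stable elements of $H^{2i}(Q;\Z)$ (\cite{Brown}, III.10.3). The class $c_i(\rho_Q)$ is stable, because $\rho_Q$ pulls back to $\rho_{Q'}$ along every monomorphism $Q'\to Q$. This gives existence and uniqueness. Naturality follows from uniqueness.
\end{proof}

\begin{Lem}\label{extension}
Let $X$ be a $G$-complex of dimension $n$ with $N$-bounded stabilizers, and let $e=(2N)^n$. For each $i$ there is a class in $H^{2ie}_G(X;\Lambda)$ whose restriction to every orbit $G/F$ of $0$-cells is $c_i(F)^e$.
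\end{Lem}

\begin{proof}
We construct classes $u_s$ on the skeleta $X^s$ which restrict to $c_i(F)^{(2N)^s}$ on the orbits of $0$-cells. This requirement defines $u_0$. Assume that $u_s$ is given, and let $G/F\times S^s\to X^s$ be the attaching map of an orbit of $(s+1)$-cells.

Every point of the subcomplex $(X^s)^F$ can be joined inside it to a $0$-cell. By \ref{classes}, the restriction of $u_s$ to $G/F\times\{x\}$ is therefore $a=c_i(F)^{(2N)^s}$ for every $x\in S^s$. If $s=0$, this shows that the pullback of $u_0$ extends over $G/F\times D^1$, and so do its powers.

If $s>0$, the pullback of $u_s$ to $H^*(BF\times S^s;\Lambda)$ has the form $a+b\theta$, where $\theta$ generates $H^s(S^s;\Lambda)$. The class $a$ has even degree, $Na=0$ and $\theta^2=0$. Hence
$$(a+b\theta)^{2N}=a^{2N}+2Na^{2N-1}b\theta=a^{2N},$$
which extends over $G/F\times D^{s+1}$.

The exponent $2N$ is the same for all orbits of cells. By the Mayer-Vietoris sequence, $u_s^{2N}$ extends to a class $u_{s+1}$ on $X^{s+1}$.
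\end{proof}

\begin{Prop}\label{parameters}
Let $N,n,Y$ be as in (NC) and let $e=(2N)^n$. There are classes $\zeta_i\in H^{2ie}(G;k)$, $1\le i\le N$, with the following property. If a subgroup $Q\in\mathcal{Q}$ fixes a point of $Y$, then $\zeta_i$ restricts to the image of $c_i(\rho_Q)^e$ in $H^*(Q;k)$.
\end{Prop}

\begin{proof}
Apply \ref{extension} to $Y^{*(n+1)}$, change coefficients from $\Lambda$ to $k$, and use \ref{descent}.
\end{proof}

\section{Koszul objects}\label{Koszul}

We now show that the classes $\zeta_i$ form a system of parameters. We use the complexes which Benson and Carlson associate to cohomology classes of a finite group (\cite{BC}).

For a class $\zeta\in H^d(G;k)$ of even degree $d>0$, choose a triangle
$$L(\zeta)\longrightarrow k\xrightarrow{\ \zeta\ }k[d]\longrightarrow L(\zeta)[1].$$
The homology of $L(\zeta)$ is $k$ in degrees $0$ and $d-1$ and vanishes in the other degrees. For any complex $C$ and any module $M$ there is an exact sequence
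\begin{multline*}
\Ext^{t-d}_{kG}(C,M)\xrightarrow{\ \zeta\ }\Ext^t_{kG}(C,M)\longrightarrow\Ext^t_{kG}(C\otimes L(\zeta),M)\\
\longrightarrow\Ext^{t-d+1}_{kG}(C,M)\xrightarrow{\ \zeta\ }\Ext^{t+1}_{kG}(C,M).\tag{$\ast\ast$}
\end{multline*}
In particular, $\zeta^2$ annihilates $\Ext^*_{kG}(C\otimes L(\zeta),M)$.

\begin{Lem}\label{perfect}
Let $Q\in\mathcal{Q}$ and $e\ge1$, and put $z_i=c_i(\rho_Q)^e\in H^*(Q;\Z)$. Then
$$L_Q=L(z_1)\otimes\cdots\otimes L(z_N)$$
is isomorphic in $D(\Z Q)$ to a bounded complex of projective modules.
\end{Lem}

\begin{proof}
This is clear for the trivial group, so let $Q$ be a non-trivial $\ell$-group. Since $\rho_Q$ is faithful, $H^*(Q;\F_\ell)$ is a finite module over the subring generated by the Chern classes of $\rho_Q$ (\cite{Venkov}, \cite{Quillen}). Hence it is finite over $\Z[z_1,\ldots,z_N]$. By $(\ast\ast)$ the same is true of $\Ext^*_{\Z Q}(L_Q,\F_\ell)$. This last module is annihilated by every $z_i^2$, so it vanishes in large degrees.

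Choose a bounded below resolution $F_*$ of $L_Q$ by finitely generated free $\Z Q$-modules. Let $s$ exceed the top degree of the homology of $L_Q$, and let $\Omega$ be the cokernel of $F_{s+1}\to F_s$. It embeds in $F_{s-1}$, so it is free over $\Z$. For large $t$ we have
$$\Ext^t_{\F_\ell Q}(\Omega/\ell\Omega,\F_\ell)\iso\Ext^t_{\Z Q}(\Omega,\F_\ell)\iso\Ext^{t+s}_{\Z Q}(L_Q,\F_\ell)=0.$$
As $\F_\ell Q$ is local and self-injective, $\Omega/\ell\Omega$ is free over it. Therefore $\Omega$ is projective over $\Z Q$ (\cite{Brown}, VI.8), and we may truncate $F_*$ in degree $s$.
\end{proof}

\begin{Thm}\label{criterion}
Assume that $G$ satisfies (NC), and let $R\subset H^*(G;k)$ be the $k$-subalgebra generated by the classes $\zeta_1,\ldots,\zeta_N$ of \ref{parameters}. There is an integer $t_1$ with the following property. If $M$ is a $kG$-module and $H^t(G;M)$ is finitely generated over $k$ for all $t\le t_1$, then $H^*(G;M)$ is a finitely generated $R$-module.
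\end{Thm}

\begin{proof}
Put $L_j=L(\zeta_1)\otimes\cdots\otimes L(\zeta_j)$, with $L_0=k$, and let $L=L_N$. We first show that $\Ext^t_{kG}(L,M)$ vanishes above a bound which does not depend on $M$.

By \ref{perfect} there is an integer $t_0$ such that $\Ext^t_{\Z Q}(L_Q,-)$ vanishes on all modules, for all $t>t_0$ and all $Q\in\mathcal{Q}$. Let $F\le G$ fix a point of $Y$, and let $Q\le F$ be in $\mathcal{Q}$. By \ref{parameters}, the restriction of $L$ to $Q$ is obtained from $L_Q$ by derived extension of scalars to $k$. Hence
$$\Ext^t_{kQ}(L,M)\iso\Ext^t_{\Z Q}(L_Q,M)=0\quad\text{for }t>t_0.$$
The transfer then shows that $\Ext^t_{kF}(L,M)$ is killed by the index $[F:Q]$. Since $F$ is $N$-bounded, the greatest common divisor of these indices is invertible in $k$. So $\Ext^t_{kF}(L,M)=0$ for $t>t_0$.

Now filter $Y^{*n}$ by its skeleta. The cells of dimension $s$ contribute to $\Ext^t_{kG}(L\otimes C_*(Y^{*n}),M)$ a product of groups $\Ext^{t-s}_{kF}(L,M)$, with $F$ as above. So this group vanishes for $t>t_1$, where $t_1=t_0+n-1$. By (NC) and $(\ast)$, $k$ is a direct summand of $C_*(Y^{*n})$ in $D(kG)$. We conclude that
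$$\Ext^t_{kG}(L,M)=0\quad\text{for }t>t_1.$$

Assume now that $M$ is as in the statement. Write $B_j=\Ext^*_{kG}(L_j,M)$, a graded $R$-module which vanishes in negative degrees. By $(\ast\ast)$ and induction on $j$, each $B_j$ is finitely generated over $k$ in degrees $\le t_1$. Hence $B_N$ is finitely generated over $k$, and so over $R$.

Suppose that $B_j$ is finitely generated over $R$. By $(\ast\ast)$, the quotient $B_{j-1}/\zeta_jB_{j-1}$ embeds in $B_j$. As $R$ is noetherian, this quotient is finitely generated. Homogeneous lifts of its generators generate $B_{j-1}$, by induction on the degree. By descending induction, $B_0=H^*(G;M)$ is finitely generated over $R$.
\end{proof}

\section{Kac-Moody groups over finite fields}\label{KM}

In this section $G$ is the value of a Tits functor (\cite{Tits}) on a finite field of characteristic $p$, and $p$ is invertible in $k$. The generalized Cartan matrix is arbitrary. Many of these groups are simple modulo their center (\cite{CR}), so torsion cannot be removed by passing to a subgroup of finite index.

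Let $W$ be the Weyl group and $\Phi$ the set of real roots. Let $U_\alpha$ be the root groups and $U^+$ the subgroup generated by the positive ones. A set $J$ of simple roots is \emph{spherical} if $W_J$ is finite. We use the following standard facts (\cite{Remy}; \cite{AB}, chapters 6, 8 and 12; \cite{Davis}).

\begin{enumerate}
\item The Davis realizations $X_+$, $X_-$ of the two buildings of $G$ are finite dimensional CAT(0) complexes. $G$ has finitely many orbits of cells in $X_+$. The stabilizers are the conjugates of the parabolic subgroups $P_J$ with $J$ spherical.
\item For $J$ spherical there is a Levi decomposition $P_J=H_J\ltimes V_J$ with $H_J$ finite. We have $U^+=U^J\ltimes V_J$, where $U^J$ is generated by the $U_\alpha$ with $\alpha\in\Phi_J^+$. The other positive root groups lie in $V_J$ (\cite{Remy}, 6.2).
\item The standard apartment $\Sigma\subset X_-$ is a strict fundamental domain for $U^+$. Each $U_\alpha$ fixes a closed convex half-apartment $D_\alpha\subset\Sigma$, bounded by the wall of $\alpha$. The stabilizer in $U^+$ of $x\in\Sigma$ is the finite $p$-group generated by the $U_\alpha$ with $\alpha>0$ and $x\in D_\alpha$.
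\end{enumerate}

The next lemma allows us to replace a parabolic subgroup by its Levi factor. With coefficients in a finite prime field it is due to Aguad\'e and Ruiz in rank two (\cite{AR}, section 4) and to Foley in general (\cite{Foley}). We include a proof for our coefficients.

\begin{Lem}\label{radical}
If $J$ is spherical, then $H^*(V_J;k)=k$ and $H^*(P_J;k)\iso H^*(H_J;k)$.
\end{Lem}

\begin{proof}
$V_J$ acts on the contractible complex $X_-$, and its stabilizers are finite $p$-groups. So $H^*(V_J;k)\iso H^*(V_J\backslash X_-;k)$. By (2) and (3),
$$V_J\backslash X_-=(U^J\times\Sigma)/\!\sim,$$
where $(u,x)\sim(u',x)$ if and only if $u^{-1}u'$ lies in the subgroup generated by the $U_\alpha$ with $\alpha\in\Phi_J^+$ and $x\in D_\alpha$.

Let $o\in\Sigma$ be a point fixed by $W_J$. It lies in $D_\alpha$ for every $\alpha\in\Phi_J^+$. The geodesic contraction of $\Sigma$ to $o$ therefore preserves each of these convex sets, and so it respects the relation $\sim$. All the points $(u,o)$ are equivalent. Hence $V_J\backslash X_-$ is contractible. The second assertion follows from the Lyndon-Hochschild-Serre spectral sequence.
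\end{proof}

\begin{Prop}\label{KMfinite}
$G$ satisfies (NC), and each $H^t(G;k)$ is a finitely generated $k$-module.
\end{Prop}

\begin{proof}
Let $F$ be the stabilizer of a cell of $X_+\times X_-$. After conjugation, $F\le P_J$ with $J$ spherical. By (3), $F\cap V_J$ is a finite $p$-group, and $F/(F\cap V_J)$ embeds in $H_J$. There are finitely many sets $J$, so these stabilizers are $N$-bounded for a single $N$. Now (NC) follows from \ref{action}. The second assertion follows from (1), \ref{radical} and the spectral sequence of the action on $X_+$.
\end{proof}

\section{Arithmetic groups over function fields}\label{arithmetic}

Let $K$ be a global function field of characteristic $p$, with ring of adeles $\A$ and normalized absolute values. Let $S$ be a finite non-empty set of places and $\GG$ a connected reductive $K$-group. We write $\GG(\A)=G_S\times\GG(\A^S)$. A subgroup $\Gamma\le\GG(K)$ is \emph{$S$-arithmetic} if it is commensurable with the intersection of $\GG(K)$ and a compact open subgroup of $\GG(\A^S)$. For isotropic almost simple $\GG$, such a group is not of type $\FP$ over $\Z$ (\cite{BW}).

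Let $\Delta$ be the spherical building of $\GG$ over $K$. Its vertices are the maximal proper parabolic $K$-subgroups. As in Quillen's argument for $GL_n$ (\cite{Grayson}), we compare $\Delta$ with the cusps of a Euclidean building. We do not determine the homotopy type of the cusps. It is enough to show that $\Delta$ is a homological retract of a union of horoballs.

Fix a maximal $K$-split torus $A$ and a minimal parabolic $K$-subgroup $P_0\supset A$, with simple roots $\Pi$. Let $A_0$ be the maximal central split torus, and let $\mathfrak{a}=X_*(A/A_0)\otimes\R$, with an inner product invariant under the relative Weyl group. The unit sphere of $\mathfrak{a}$ is an apartment of $\Delta$, and $\Delta$ becomes a CAT(1) space (\cite{BH}, II.10A). We quote two results of reduction theory.

\begin{Thm}\label{reduction}
(\cite{Harder69}, \cite{Behr}, \cite{Springer})
\begin{enumerate}
\item There are a compact set $\Omega\subset\GG(\A)$ and a constant $c>0$ such that every element of $\GG(\A)$ has the form $\gamma a\omega$, with $\gamma\in\GG(K)$, $\omega\in\Omega$, $a\in A(\A)$ and $|\alpha(a)|\ge c$ for all $\alpha\in\Pi$.
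\item $\Gamma$ has finitely many orbits of simplices in $\Delta$.\qed
\end{enumerate}
\end{Thm}

The product of the extended Bruhat-Tits buildings of $\GG$ at the places of $S$ has a natural affine map to $\Hom(X^*_K(\GG),\R)$. An element $g\in G_S$ acts on the target as the translation by $\chi\mapsto\sum_{v\in S}\log|\chi(g_v)|_v$. These translations form a discrete group. Let $X$ be the fiber over $0$ and let $G_S^1$ be its stabilizer.

Then $X$ is a CAT(0) space, and $G_S^1$ acts on it properly and cocompactly. By the product formula, $\Gamma$ is a discrete subgroup of $G_S^1$. The space $X$ is the product of a locally finite polysimplicial complex and a Euclidean space, on which $\Gamma$ acts through a discrete group of translations. So $X$ has a locally finite $\Gamma$-invariant triangulation. Fix such a triangulation and a base point $o\in X$.

Let $V$ be the direct sum of the exterior algebra of $\operatorname{Lie}(\GG)$ and a faithful representation. For $v\in S$ there is a $\GG(K_v)$-equivariant map from the extended building of $\GG$ to the space of ultrametric norms on $V(K_v)$. It sends apartments affinely into apartments, and it is isometric for suitable metrics (\cite{Landvogt}, Theorem 2.2.1). Thus each $x\in X$ gives norms $\|\cdot\|_{x,v}$ for $v\in S$. For $w\ne0$, the function $x\mapsto\log\|w\|_{x,v}$ is Lipschitz, with a constant independent of $w$. It is also convex, being a maximum of affine functions on each apartment.

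For $v\notin S$ choose $\Gamma$-invariant norms $\|\cdot\|_v$ on $V(K_v)$, almost all given by a fixed basis of $V(K)$. This is possible because $\Gamma$ is relatively compact in $\GG(\A^S)$.

For a vertex $P$ of $\Delta$, let $w_P\in V(K)$ generate the top exterior power of the Lie algebra of the unipotent radical $R_u(P)$. Define
$$h_P(x)=\sum_{v\in S}\log\|w_P\|_{x,v}+\sum_{v\notin S}\log\|w_P\|_v.$$
By the product formula this does not depend on the choice of $w_P$. Hence $h_{\gamma P\gamma^{-1}}(\gamma x)=h_P(x)$ for $\gamma\in\Gamma$. Put
$$B_P(r)=\{x\in X\mid h_P(x)<-r\},\qquad X(r)=\bigcup_PB_P(r).$$
The sets $B_P(r)$ are open and convex, and $X(r)$ is $\Gamma$-invariant.

\begin{Lem}\label{horoballs}
\noindent
\begin{enumerate}
\item Every compact subset of $X$ is disjoint from $X(r)$ for large $r$.
\item If $P_1,\ldots,P_m$ span a simplex of $\Delta$, then $\bigcap_iB_{P_i}(r)\ne\varnothing$ for all $r$.
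\item For every $r$, the complement of $X(r)$ is compact modulo $\Gamma$.
\item There is $r_0$ with the following property. For each $x\in X(r_0)$ there is a point of $\Delta$ at distance less than $\pi/2$ from every vertex $P$ with $x\in B_P(r_0)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\|\cdot\|$ denote the product of the local norms over all places, using the base point $o$ at the places of $S$. The product formula, applied to a non-zero coordinate, shows that $\log\|w\|$ is bounded below on $V(K)-\{0\}$. Together with the Lipschitz property, this proves (1).

If a vertex $P$ contains $A$, then $w_P$ is a weight vector for $A$. Its weight $\delta_P$ is a sum of roots, so it is a linear form on $\mathfrak{a}$. This form is invariant under the Weyl group of the Levi factor of $P$, and it is positive on the ray of $\mathfrak{a}$ through the vertex $P$. Hence $\delta_P$ is a positive multiple of the inner product with that vertex. Let $P_\alpha$, $\alpha\in\Pi$, be the vertices of the chamber $P_0$. The forms $\delta_{P_\alpha}$ are positive multiples of the fundamental weights. They are non-negative on the dominant cone and positive in its interior.

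To prove (2) we may assume that the $P_i$ are the vertices $\gamma P_\alpha\gamma^{-1}$ of a chamber. Choose $v\in S$ and a strictly dominant cocharacter $\lambda$ of $A$ with values in the derived group. For $z\in K_v^\times$ let $x=\gamma\lambda(z)\gamma^{-1}o$, where the element acts at the place $v$ only. Then $x\in X$, and for $P=\gamma P_\alpha\gamma^{-1}$ we have
$$h_P(x)=h_P(o)-\delta_{P_\alpha}(\lambda)\log|z|_v.$$
This tends to $-\infty$ with $|z|_v\to\infty$, for all $\alpha$ at once.

For (3) and (4), write $x\in X$ as $gy$, with $g\in G_S^1$ and $y$ in a fixed compact set. View $g$ as an adele and write $g=\gamma a\omega$ as in \ref{reduction}. For every vertex $P$,
$$h_P(x)=\log\|a^{-1}\gamma^{-1}w_P\|+O(1).$$
Here and below the error terms are bounded independently of $x$ and $P$. Define $H(a)\in X_*(A)\otimes\R$ by $\mu(H(a))=\log|\mu(a)|$ for all characters $\mu$ of $A$. Its image in $\mathfrak{a}$ is at bounded distance from some point $H^+$ of the closed dominant cone.

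For $P=\gamma P_\alpha\gamma^{-1}$ we obtain $h_P(x)=-\delta_{P_\alpha}(H^+)+O(1)$. If $x\notin X(r)$, the numbers $\delta_{P_\alpha}(H^+)$ are therefore bounded above in terms of $r$, and so $H^+$ is bounded. Since $g\in G_S^1$, the numbers $\log|\chi(a)|$ are bounded for each $\chi\in X_K^*(\GG)$. Hence $H(a)$ is bounded.

The idele classes of norm one form a compact group. It follows that $g=\gamma'\omega'$, with $\gamma'\in\GG(K)$ and $\omega'$ in a compact set depending only on $r$. The components of $g$ outside $S$ are trivial, so $\gamma'$ lies in a fixed compact subset of $\GG(\A^S)$. It thus belongs to one of finitely many cosets $\Gamma\gamma_j$. This proves (3).

Finally let $P$ be any vertex. By the Bruhat decomposition, $\gamma^{-1}P\gamma=uP'u^{-1}$ with $u\in R_u(P_0)(K)$ and $P'\supset A$. The component of $uw_{P'}$ of weight $\delta_{P'}$ is $w_{P'}$. The projections onto the weight spaces are defined over $K$, so they increase $\|\cdot\|$ at most by a constant factor. Therefore
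$$h_P(x)\ge\log\|a^{-1}w_{P'}\|-O(1)\ge-\delta_{P'}(H^+)-r_0$$
for a suitable constant $r_0$.

If $x\in B_P(r_0)$, we get $\delta_{P'}(H^+)>0$. So $H^+\ne0$, and its direction $\eta\in\Delta$ is at distance less than $\pi/2$ from $P'$. The point $\eta$ lies in the closed chamber of $P_0$, so it is fixed by $u$. Hence $\gamma\eta$ is at distance less than $\pi/2$ from $P$. As $\gamma\eta$ does not depend on $P$, this proves (4).
\end{proof}

For a $\Gamma$-space $Z$, let $\widetilde{H}^\Gamma_*(Z)$ be the homology of $\Gamma$ with coefficients in the augmented integral chain complex of $Z$. We allow $Z=\varnothing$.

\begin{Prop}\label{Steinberg}
Each group $\widetilde{H}_t^\Gamma(\Delta)$ is finitely generated.
\end{Prop}

\begin{proof}
We use the nerve theorem in the following form. Given an invariant open cover of a $\Gamma$-space whose non-empty finite intersections are contractible, the space and the nerve have isomorphic augmented chain complexes in $D(\Z\Gamma)$. The isomorphism comes from the \v{C}ech double complex, so it is natural for inclusions of covers.

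Let $\mathcal{M}$ be the nerve of the family of open balls of radius $\pi/2$ about the vertices of $\Delta$. These balls are convex, so their non-empty finite intersections are contractible. Any two vertices of a chamber are at distance at most $\pi/2$. Hence each ball contains the open star of its center. The open stars cover $\Delta$, their non-empty intersections are contractible, and their nerve is $\Delta$. So the inclusion $\Delta\subset\mathcal{M}$ induces an isomorphism on $\widetilde{H}^\Gamma_*$.

Let $Z$ be the union of the closed simplices of $X$ which are contained in $X(r_0)$. By \ref{horoballs}(3), there are finitely many orbits of simplices outside $Z$. Their stabilizers are finite and $X$ is contractible. Therefore
$$\widetilde{H}^\Gamma_t(Z)\iso H^\Gamma_{t+1}(X,Z)$$
is finitely generated. By \ref{horoballs}(1), there is $r_1>r_0$ with $X(r_1)\subset Z$.

Let $\mathcal{N}(r)$ be the nerve of the cover of $X(r)$ by the convex sets $B_P(r)$. By \ref{horoballs}(2) and (4), we have inclusions
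$$\Delta\subset\mathcal{N}(r_1)\subset\mathcal{N}(r_0)\subset\mathcal{M}.$$
On $\widetilde{H}^\Gamma_*$ the composite is an isomorphism. The middle map corresponds to the inclusion $X(r_1)\subset X(r_0)$, which factors through $Z$. So $\widetilde{H}^\Gamma_t(\Delta)$ is a direct summand of $\widetilde{H}^\Gamma_t(Z)$.
\end{proof}

\begin{Thm}\label{homology}
For every $S$-arithmetic group $\Gamma\le\GG(K)$ and every $t$, the group $H_t(\Gamma;\Z)$ is the direct sum of a finitely generated group and a $p$-group of finite exponent.
\end{Thm}

\begin{proof}
Let $\mathcal{C}$ be the class of abelian groups $B$ such that $p^jB$ is finitely generated for some $j$. It is closed under subgroups, quotients and extensions. If $B\in\mathcal{C}$, then $B$ modulo torsion is free of finite rank, the torsion prime to $p$ is finite, and the $p$-torsion has finite exponent. So it is enough to show that $H_t(\Gamma;\Z)\in\mathcal{C}$. We use induction on the semisimple $K$-rank of $\GG$.

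Let $P$ be a proper parabolic $K$-subgroup, with Levi decomposition $P=\mathbf{M}\ltimes R_u(P)$. Consider the extension
$$1\to U\to\Gamma\cap P(K)\to\Gamma_{\mathbf{M}}\to1,\qquad U=\Gamma\cap R_u(P)(K).$$
The subgroup $\Gamma_{\mathbf{M}}\le\mathbf{M}(K)$ contains $\Gamma\cap\mathbf{M}(K)$, and it is relatively compact in $\mathbf{M}(\A^S)$. So it is $S$-arithmetic, and by induction its homology groups are in $\mathcal{C}$.

The group $U$ embeds in a group of unitriangular matrices over $K$. It thus has a finite normal series whose quotients are elementary abelian $p$-groups. The reduced integral homology of each quotient is killed by $p$. Hence $H_j(U;\Z)$ is killed by a power of $p$ for each $j>0$. The spectral sequence of the extension now shows that the homology groups of $\Gamma\cap P(K)$ are in $\mathcal{C}$.

These groups $\Gamma\cap P(K)$ are the stabilizers of the simplices of $\Delta$. By \ref{reduction}(2), each $H_t^\Gamma(\Delta)$ is in $\mathcal{C}$. This also holds when the rank is zero, since $\Delta$ is then empty. We conclude by \ref{Steinberg} and the exact sequence
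$$H_t^\Gamma(\Delta)\longrightarrow H_t(\Gamma;\Z)\longrightarrow\widetilde{H}^\Gamma_{t-1}(\Delta).$$
\end{proof}

\begin{Prop}\label{arithfinite}
If $p$ is invertible in $k$, then $\Gamma$ satisfies (NC), and each $H^t(\Gamma;k)$ is a finitely generated $k$-module.
\end{Prop}

\begin{proof}
For $v\notin S$, the group $\Gamma$ lies in a compact subgroup of $GL(V)(K_v)$. This subgroup has an open normal pro-$p$ subgroup. So the finite subgroups of $\Gamma$ are $N$-bounded for a single $N$, and \ref{action} applies to $X$. The second assertion follows from \ref{homology} and the universal coefficient theorem.
\end{proof}

\section{The cohomology ring}\label{ring}

We can now put the pieces together.

\begin{Thm}\label{Main}
Let $k$ be a non-zero commutative noetherian ring and let $G$ be one of the following:
\begin{enumerate}
\item[(a)] a group in $\LHF$ which is of type $\FP$ over $k$;
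\item[(b)] a Kac-Moody group over a finite field whose characteristic is invertible in $k$;
\item[(c)] an $S$-arithmetic subgroup of a connected reductive group over a global function field whose characteristic is invertible in $k$.
\end{enumerate}
Then $H^*(G;k)$ is a finitely generated $k$-algebra. Moreover, there is an integer $t_1$ with the following two properties.
\begin{enumerate}
\item For any $kG$-module $M$, the $H^*(G;k)$-module $H^*(G;M)$ is finitely generated if and only if $H^t(G;M)$ is finitely generated over $k$ for $t\le t_1$.
\item For any subgroup $H\le G$, the $k$-algebra $H^*(H;k)$ is finitely generated if and only if $H^t(H;k)$ is finitely generated over $k$ for $t\le t_1$. In this case it is a finite module over $H^*(G;k)$.
\end{enumerate}
\end{Thm}

\begin{proof}
In each case $G$ satisfies (NC), and every $H^t(G;k)$ is finitely generated over $k$. In case (a) this follows from \ref{hierarchy} and the definition of type $\FP$. In cases (b) and (c) it is the content of \ref{KMfinite} and \ref{arithfinite}. By \ref{criterion}, $H^*(G;k)$ is a finite module over a finitely generated subalgebra, so it is a finitely generated algebra.

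The conditions in (1) and (2) are clearly necessary. The condition in (1) is sufficient by \ref{criterion}. For (2), apply (1) to the module coinduced from the trivial $kH$-module, and recall that Shapiro's isomorphism is $H^*(G;k)$-linear.
\end{proof}

\begin{Cor}\label{consequences}
Let $G$ be a group in $\LHF$ of type $\FP$ over $k$.
\begin{enumerate}
\item Let $M'$ be a $kG$-module of type $\FP$ which is projective over $k$, and let $M$ be a $kG$-module which is finitely generated over $k$. Then $\Ext^*_{kG}(M',M)$ is a noetherian $H^*(G;k)$-module. If $k$ is a field, its Poincar\'e series is a rational function.
\item For every subgroup $H$, the kernel of the restriction $H^*(G;k)\to H^*(H;k)$ is a finitely generated ideal.
\end{enumerate}
\end{Cor}

\begin{proof}
Each $\Ext^t_{kG}(M',M)\iso H^t(G;\Hom_k(M',M))$ is finitely generated over $k$. So (1) follows from \ref{Main} and the Hilbert-Serre theorem. Statement (2) holds because $H^*(G;k)$ is noetherian.
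\end{proof}

\begin{Rm}
Whether \ref{consequences}(2) holds for subgroups of finite index is a question of Bartholdi. Meir (\cite{Meir}) answered it positively for groups of type $\FP$ and finite virtual cohomological dimension, and negatively for general groups of type $\FP$.
\end{Rm}

\section{The limits of finite generation}\label{limits}

Each hypothesis above excludes a known example.

The hierarchy is needed in \ref{Main}(a). Thompson's group $F$ is of type $\FP$. Its integral cohomology ring is the tensor product of an exterior algebra on two classes of degree one and a divided power algebra on a class of degree two (\cite{BrownF}). This ring is not finitely generated, and neither is its reduction modulo any prime.

The bound on the stabilizers is needed in (NC). The group $GL_\infty(\F_q)$ is countable and locally finite, so it acts on a tree with finite stabilizers. For a prime $\ell$ not dividing $q$, its mod $\ell$ cohomology is finite in each degree but contains a polynomial algebra on infinitely many generators (\cite{QuillenGL}). This example also shows that, in \ref{Main}(a), type $\FP$ cannot be weakened to finite generation of each cohomology group.

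The characteristic has to be inverted in \ref{Main}(c), and the $p$-group in \ref{homology} can be infinite. By Nagao's theorem (\cite{Serre}, II.1.6), $SL_2(\F_2[t])$ is the amalgamated product of $SL_2(\F_2)$ and the additive group $\F_2[t]$ over a group of order two. So it maps onto an infinite elementary abelian $2$-group, and its first cohomology group with coefficients in $\F_2$ is infinite.

\end{document}
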